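\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,enumitem}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{fact}[theorem]{Fact}
\numberwithin{equation}{section}

\newcommand{\cH}{\mathcal H}
\newcommand{\cB}{\mathcal B}
\newcommand{\cP}{\mathcal P}
\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathbb E}
\newcommand{\p}{\mathbb P}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Bad}{Bad}

\begin{document}

\title{Exact bounds for the chromatic index of $k$-uniform hypergraphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Alon and Kim conjectured in 1997 that a $k$-uniform $t$-simple hypergraph $\cH$ of maximum degree $D$ has chromatic index at most $(t-1+1/t+o(1))D$, and Qiao, Lu, and Song recently proved this. We determine when the error term can be deleted. For $k\ge t\ge2$, the bound
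$$\chi'(\cH)\le (t-1+1/t)D$$
holds for all large $D$ if and only if $k<2t$ or there is no projective plane of order $t-1$. In particular, Shannon's theorem extends to $k$-uniform hypergraphs of large degree. The proof rests on a stability theorem that needs only small $(t+1)$-codegrees. We also disprove, for every $k\ge3$, Kahn's conjecture that the chromatic index is asymptotic to the fractional chromatic index.
\end{abstract}

\maketitle

\section{Introduction}

Our hypergraphs are finite, and their edges are nonempty and may be repeated. The \textit{rank} of a hypergraph $\cH$ is the largest size of an edge, and the \textit{codegree} of a vertex set is the number of edges containing it. We call $\cH$ \textit{$t$-simple} if all sets of $t+1$ vertices have codegree at most one. The \textit{chromatic index} $\chi'(\cH)$ is the least number of matchings that cover $E(\cH)$, and $\chi'_f(\cH)$ and $\chi'_\ell(\cH)$ denote its fractional and list versions. This paper concerns two conjectures from the 1990s.

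\begin{conjecture}[Alon and Kim \cite{AK}]\label{conj:AK}
Fix $k\ge t\ge1$. As $D\to\infty$, every $k$-uniform $t$-simple hypergraph $\cH$ of maximum degree at most $D$ satisfies $\chi'(\cH)\le(t-1+1/t+o(1))D$.
\end{conjecture}

\begin{conjecture}[Kahn \cite{K96}]\label{conj:K}
Fix $k$. As $\chi'_f(\cH)\to\infty$, every hypergraph $\cH$ of rank at most $k$ satisfies $\chi'_\ell(\cH)\le(1+o(1))\chi'_f(\cH)$.
\end{conjecture}

The case $t=1$ of Conjecture~\ref{conj:AK} follows from the theorem of Pippenger and Spencer \cite{PS}. Frederickson, Hao, and Kelly \cite{FHK} obtained the coefficients $2.3581$ for $(k,t)=(3,2)$, $2.6791$ for $(k,t)=(3,3)$, and $k-1/2+O(k^{-1/2})$ for $t=k$. Qiao, Lu, and Song \cite{QLS} then proved the whole conjecture.

Three older results have no error term. Shannon \cite{Sh} proved $\chi'\le 3D/2$ for multigraphs. F\"uredi, Kahn, and Seymour \cite{FKS} proved $\chi'_f\le(k-1+1/k)D$ for $k$-uniform hypergraphs. Alon and Kim \cite{AK} proved the bound $(t-1+1/t)D$ for intersecting hypergraphs of large degree. We determine the pairs $(k,t)$ for which this exact bound holds without the intersecting assumption.

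Kahn \cite{K00} proved Conjecture~\ref{conj:K} for $k=2$. To our knowledge it has been open for every $k\ge3$, even with $\chi'$ in place of $\chi'_\ell$; see the survey \cite{survey}. We show that it fails in all these cases.

\subsection{Exact bounds and stability}

Our main result is the following.

\begin{theorem}\label{thm:exact}
For every $t\ge2$ there is $D_0$ such that if $D\ge D_0$ and $\cH$ is a $t$-simple hypergraph of rank at most $2t-1$ and maximum degree at most $D$, then
$$\chi'(\cH)\le (t-1+1/t)D.$$
\end{theorem}

For the three classes treated in \cite{FHK}, this gives $3D/2$, $7D/3$, and $(k-1+1/k)D$. Throughout the paper we write
$$n:=t^2-t+1,\qquad c:=t-1+\frac1t=\frac nt,\qquad c_*:=t-1+\frac1{2t}.$$
A \textit{plane} is a projective plane of order $t-1$, with $n$ points and $n$ lines of size $t$. For $t=2$ it is a triangle. If a plane exists and $t\mid D$, then taking each line $D/t$ times gives equality in Theorem~\ref{thm:exact}. Adding vertices of degree one makes this example $k$-uniform \cite{AK}.

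The next theorem says that every nearly extremal hypergraph contains most of this example. Given $D$, call a plane on vertices of $\cH$ \textit{$\beta$-full} if each of its lines has codegree at least $(1-\beta)D/t$.

\begin{theorem}\label{thm:stab}
For all $t\ge2$ and $\beta>0$ there is $\delta>0$ such that for every $k$ there are $\xi,D_0>0$ with the following property. Let $D\ge D_0$, and let $\cH$ have rank at most $k$ and maximum degree at most $D$. If all sets of $t+1$ vertices have codegree at most $\xi D$ and $\cH$ has no $\beta$-full plane, then $\chi'(\cH)\le(c-\delta)D$.
\end{theorem}

Together these theorems give the classification.

\begin{corollary}\label{cor:class}
Let $k\ge t\ge2$. The bound $\chi'(\cH)\le cD$ holds for all sufficiently large $D$ and all $k$-uniform $t$-simple $\cH$ of maximum degree at most $D$ if and only if $k<2t$ or there is no projective plane of order $t-1$.
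\end{corollary}

We also obtain a strengthening of Conjecture~\ref{conj:AK} proposed by Kahn (see \cite{AK,survey}). It is probably within reach of the method of \cite{QLS} as well.

\begin{corollary}\label{cor:codeg}
For all $k\ge t\ge2$ and $\eps>0$ there is $\xi>0$ such that the following holds for large $D$. If $\cH$ has rank at most $k$ and maximum degree at most $D$, and all sets of $t+1$ vertices have codegree at most $\xi D$, then $\chi'(\cH)\le(c+\eps)D$.
\end{corollary}

The Fano plane shows that Theorem~\ref{thm:exact} needs a lower bound on $D$, already for $t=2$. We do not know whether one is needed when the rank is at most $t$, and we do not prove list versions of these results.

\subsection{The fractional chromatic index}

Since $\chi'_\ell\ge\chi'$, the following theorem disproves Conjecture~\ref{conj:K} for every $k\ge3$.

\begin{theorem}\label{thm:counter}
There is an absolute constant $a>0$ such that for every $k\ge3$ there are $k$-uniform hypergraphs $\cH$ with $\chi'_f(\cH)$ arbitrarily large and
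$$\chi'(\cH)\ge(1+a\log k)\,\chi'_f(\cH).$$
\end{theorem}

\subsection{A general sampling theorem}

Both upper bounds come from one statement about a single color. A family of random variables is \textit{$K$-local} if they are functions of mutually independent \textit{inputs}, each of them reads at most $K$ inputs, and each input is read by at most $K$ of them. A random subset of a fixed set is $K$-local if its indicator variables are.

\begin{theorem}\label{thm:sample}
For all $t\ge2$ and $\beta>0$ there is $\delta\in(0,1)$ such that for all $k$ and $\eps>0$ there are $K,\xi,D_0>0$ with the following property. Suppose that $D$ and $\cH$ satisfy the hypotheses of Theorem~\ref{thm:stab} with these constants. Then there is a nonempty list of at most $K$ random pairs $(S,w)$, called \emph{phases}. In each phase, $S$ is a $K$-local random matching of a hypergraph on $V(\cH)$ of rank at most $k$ and maximum degree at most $K$, and $w:E(\cH)\to[0,K/D]$ is $D^3$-local with the same inputs. Moreover:
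\begin{enumerate}[label=\textup{(S\arabic*)}]
\item\label{S1} every edge of positive weight is a union of members of $S$;
\item\label{S2} the edges containing a given member of $S$ have total weight at most $1$, and those containing two given members have total weight at most $\eps$;
\item\label{S3} $S$ covers each vertex $v$ with probability at most $\deg_{\cH}(v)/(c_*D)+\eps$;
\item\label{S4} for each edge $e$, the average of $\E[w(e)]$ over the phases is at least $1/((c-\delta)D)$.
\end{enumerate}
\end{theorem}

\subsection{Outline of the paper}

Section~\ref{sec:tools} collects tools. Section~\ref{sec:color} derives the upper bounds from Theorem~\ref{thm:sample}, which is proved in Section~\ref{sec:sample}. Section~\ref{sec:counter} proves Theorem~\ref{thm:counter} and can be read independently.

The proof of Theorem~\ref{thm:sample} follows the reduction of Qiao, Lu, and Song \cite{QLS}. Edges are split into blocks of large codegree, a matching of blocks is drawn from one of boundedly many local distributions, and edges are weighted by inverse probabilities. What we add is a rounding lemma with a ratio strictly below $c$ in the absence of full planes.

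A full plane may need every color, so Theorem~\ref{thm:exact} requires a further idea. On such a plane we let the colors choose edges, which makes the set of unused colors random. We then insert the remaining edges by short recoloring sequences.

\section{Matching lemmas and other tools}\label{sec:tools}

\begin{fact}\label{fact:block}
A set of at most $t$ points that meets every line of a plane is a line.
\end{fact}

\begin{proof}
The set has at least two points. Let $L$ be the line through two of them. If the set omits some $u\in L$, then it needs $t-1$ further points to meet the other lines through $u$, which is too many.
\end{proof}

An \textit{$(A,B)$-hypergraph} has vertex partition $A\cup B$, and each edge has exactly one vertex in $A$. We use the following special case of the bipartite matching theorem of Delcourt and Postle.

\begin{theorem}[\cite{DP}]\label{thm:DP}
Fix $r$ and $\gamma>0$, and let $J$ be large. An $(A,B)$-hypergraph of rank at most $r$ has a matching covering $A$ if all degrees in $A$ are at least $(1+\gamma)J$, all degrees in $B$ are at most $J$, and all pairs have codegree at most $\sqrt J$.
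\end{theorem}

When edges carry nonnegative weights, the \textit{load} of a vertex or a pair is the total weight of the edges containing it.

\begin{lemma}\label{lem:match}
For all $r$ and $\gamma>0$ there is $\eps_0(r,\gamma)>0$ such that a weighted $(A,B)$-hypergraph of rank at most $r$ has a matching covering $A$ in each of the following cases:
\begin{enumerate}[label=\textup{(\alph*)}]
\item loads are at least $1+\gamma$ in $A$, at most $1$ in $B$, and at most $\eps_0$ on pairs;
\item loads are at least $1$ in $A$ and at most $1/(4r)$ in $B$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Take $J$ large and $\eps_0=1/J$, and multiply the weights by $J$. Each edge contributes to at most $r^2$ loads. By the Beck--Fiala theorem \cite{BF}, we can therefore round each weight up or down to an integer while changing every load by at most $r^2$. Regard the integers as multiplicities and apply Theorem~\ref{thm:DP} with $\gamma/2$ and $J+r^2$.

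(b) Replace an edge of weight $z$ by $\lfloor Jz\rfloor$ copies, with $J$ so large that all degrees in $A$ are at least $J/2$. Each copy shares a vertex of $B$ with at most $J/4$ others. Haxell \cite{Hax} proved that a graph of maximum degree $\Delta$, partitioned into nonempty classes of size at least $2\Delta$, has an independent transversal. Apply this with one class for each vertex of $A$.
\end{proof}

We say that an event holds \textit{with high probability} (whp) if it fails with probability $\exp(-\Omega(D))$, all other parameters being fixed. By the Lov\'asz Local Lemma, if each event of a $D^{O(1)}$-local family holds whp, then for large $D$ they can all hold at once.

A $K$-local family splits into $K^2$ families of independent variables. So by Hoeffding's inequality, a sum of at most $m$ bounded $O(1)$-local terms is within $\eta m$ of its mean with probability $1-\exp(-\Omega(m))$, for any fixed $\eta>0$.

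Let $\cH$ have rank at most $k$ and maximum degree at most $D$, and let $\theta>\theta'>0$. A set $e$ of at most $k$ vertices is \textit{$(\theta,\theta')$-separated} if no pair in $e$ has codegree in $[\theta'D,\theta D)$. Its \textit{blocks} are the components of the graph on $e$ formed by the pairs of codegree at least $\theta D$. A vertex of $\cH$ is in at most $k/\theta$ such pairs, so it lies in at most $d(k,\theta)$ possible blocks, for some function $d$. Two blocks of a separated set lie together in fewer than $\theta'D$ edges.

The first conclusion of the next lemma is a version of the variance estimate in \cite{QLS}.

\begin{lemma}\label{lem:crowd}
For all $k,K\ge1$ and $\eta>0$ there is $\theta>0$ such that the following holds. Let $S$ be a $K$-local random subset of $\cB$. Let $(B(e))_{e\in E}$ be subsets of $\cB$ of size at most $k$ with $\pi_e:=\p[B(e)\subseteq S]\ge1/K$. Suppose that each $a\in\cB$ lies in $m_a\le D$ of these sets, and any two elements lie together in at most $\theta D$ of them. Call $a$ \emph{crowded} if $m_a>0$ and
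$$W_a:=\sum_{e:\,a\in B(e)}\frac{\mathbf 1[B(e)\setminus\{a\}\subseteq S]}{\pi_e}>\frac{m_a}{\p[a\in S]}+\eta D.$$
Then each element is crowded with probability at most $\eta$. Moreover, any given set of at most $kD$ elements whp contains at most $\eta D$ crowded ones.
\end{lemma}

\begin{proof}
We may ignore elements with $m_a=0$. A term of $W_a$ shares an input with at most $kK^2\theta D$ terms, so $\Var W_a\le kK^4\theta D^2$. Put $\mu_a:=m_a/\p[a\in S]=\E[W_a\mid a\in S]$. Since $\p[a\in S]\ge1/K$, we have $|\E W_a-\mu_a|\le K\sqrt{\Var W_a}$. Thus $\E|W_a-\mu_a|\le\eta^2D/(2k)$ for small $\theta$, and Markov's inequality gives the first conclusion.

Let $F$ be the sum of $|W_a-\mu_a|/D$ over the given set, so that $\E F\le\eta^2D/2$. An input read by $s$ of the terms involved changes $F$ by at most $sK/D$. Each of these bounds is at most $kK^2$, and their sum is at most $k^2K^2D$. By McDiarmid's inequality, whp $F\le\eta^2D$. This gives the second conclusion.
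\end{proof}

\section{Coloring $t$-simple hypergraphs}\label{sec:color}

In this section we assume Theorem~\ref{thm:sample} and prove all the upper bounds.

\subsection{Proofs of Theorem~\ref{thm:stab} and Corollary~\ref{cor:codeg}}

\begin{proof}[Proof of Theorem~\ref{thm:stab}]
Take $\delta$ from Theorem~\ref{thm:sample}, and apply that theorem with $\eps=\eps_0(k+1,\delta/(2t))$. Let $q=\lfloor(c-\delta/2)D\rfloor$. Sample independent pairs $(S_\alpha,w_\alpha)$ for $\alpha\in[q]$, running cyclically through the phases. By \ref{S4}, the sum $\sum_\alpha w_\alpha(e)$ has mean at least $(q-K)/((c-\delta)D)$. As $c<t$, Hoeffding's inequality shows that whp
\begin{equation}\label{eq:ordinary}
\sum_\alpha w_\alpha(e)\ge1+\frac{\delta}{2t}.
\end{equation}
By the Local Lemma, we can fix an outcome in which this holds for every $e$.

Let $A=E(\cH)$ and $B=\{(a,\alpha):a\in S_\alpha\}$. Whenever $w_\alpha(e)>0$, form an auxiliary edge
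$$\{e\}\cup\{(a,\alpha):a\in S_\alpha,\ a\subseteq e\}$$
of weight $w_\alpha(e)$. By \ref{S2} and Lemma~\ref{lem:match}(a), some matching covers $A$, and it assigns a color to each edge of $\cH$. By \ref{S1}, two intersecting edges of color $\alpha$ would contain a common member of $S_\alpha$. So the coloring is proper, and the theorem holds with $\delta/2$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:codeg}]
Assume $\eps<1$, and put $D'=(1+\eps/t)D$ and $\beta=\eps/(4t)$. A point of a plane that is $\beta$-full with respect to $D'$ would have degree at least $(1-\beta)D'-t^2\xi D$, which exceeds $D$ for small $\xi$. Hence Theorem~\ref{thm:stab} gives $\chi'(\cH)\le cD'\le(c+\eps)D$.
\end{proof}

\subsection{Full planes and a partial coloring}

Let $\cH$ be as in Theorem~\ref{thm:exact}, and put $k=2t-1$ and $q=\lfloor cD\rfloor$. Set
$$\gamma=\frac1{2t^2},\qquad\rho=\frac1{16t^3},\qquad\kappa=\frac{\gamma\rho^t}2.$$
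Choose $\beta$ small in terms of $t$, and let $\lambda=10n\beta$. Take $\delta$ from Theorem~\ref{thm:sample}, and choose $\eps$ small in terms of $t,\beta,\delta$. Constants in $O_t$ and $\Omega_t$ depend on $t$ alone.

Let $\cP$ be the set of $\beta$-full planes. For a line $L$ of $P\in\cP$, let $C_L$ be the set of edges $e$ with $e\cap V(P)=L$, and let $C_P=\bigcup_LC_L$. Since $\cH$ is $t$-simple,
$$|C_L|\ge(1-\beta)D/t-n\ge(1-2\beta)D/t.$$
Hence each point of $P$ lies in at most $2\beta D$ edges outside $C_P$. Counting incidences also gives $|C_P|\le q$.

The planes in $\cP$ are vertex-disjoint. Indeed, suppose that $P$ and $P'$ share a point $v$. If a line of $P'$ through $v$ were not a line of $P$, it would lie in at most $t$ edges of $C_P$, and so in more than $2\beta D$ edges outside $C_P$. Thus $P$ and $P'$ have the same lines through $v$. They therefore have the same points, and repeating the argument at each point gives $P=P'$.

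As $k<2t$, an edge $e$ belongs to at most one set $C_P$. If $e\in C_L\subseteq C_P$, we call $e$ a \textit{core edge}, write $P(e)=P$, and call $e\setminus L$ its \textit{tail}. Tails have at most $t-1$ vertices, and the tails of the edges in one set $C_L$ are pairwise disjoint. All other edges are \textit{ordinary}. The ordinary edges form a hypergraph $\cH_0$ with no $\beta$-full plane.

\begin{lemma}\label{lem:partial}
There is a proper partial coloring of $\cH$ with colors in $[q]$ in which every ordinary edge is colored and the following holds. Let $\Gamma_P$ be the set of colors not used on $C_P$. We can declare some colors \emph{protected} at each vertex, and some colors \emph{spare} for each core edge, so that:
\begin{enumerate}[label=\textup{(P\arabic*)}]
\item\label{P1} $|\Gamma_P|\le2\lambda q$ for every $P$, and at most $2\rho q$ colors are protected at each vertex;
\item\label{P2} for every $v$ and $\alpha$, at most $2\lambda D$ core edges $e$ have $v$ in their tail and $\alpha\in\Gamma_{P(e)}$;
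\item\label{P3} if $\alpha$ is spare for $e$ and $v$ is in the tail of $e$, then $\alpha$ is protected at $v$, no edge of color $\alpha$ contains $v$, and $v$ is not a point of any $P\in\cP$ with $\alpha\in\Gamma_P$;
\item\label{P4} each core edge has at least $\kappa q/2$ spare colors, and each color is spare for at least $\kappa|C_L|/2$ edges of each $C_L$;
\item\label{P5} if $F\subseteq C_P$ and $T\subseteq[q]$ both have size at least $\kappa D/(8t)$, then $\alpha$ is spare for $f$ for at least $\kappa|F||T|/2$ pairs $(f,\alpha)\in F\times T$.
\end{enumerate}
\end{lemma}

\begin{proof}
Apply Theorem~\ref{thm:sample} to $\cH_0$. We first enlarge each phase $(S,w)$ so that it also serves the core edges. Sets added to $S$ at different stages are treated as different objects, even when they have the same vertices.

\smallskip\noindent\textit{Adding lines.}
By \ref{S3}, $S$ misses a given $P\in\cP$ with probability at least $1-3n\beta\ge1-\lambda$. On this event we toss a coin, and on success we add a uniformly random line of $P$ to $S$. Choose the bias so that each line is added with overall probability $(1-\lambda)/n$.

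\smallskip\noindent\textit{Adding tails.}
Take constants $1=\theta_1>\dots>\theta_{k^2+1}>0$, each sufficiently small in terms of all earlier constants. The \textit{level} of a core edge is the least $j$ for which its tail is $(\theta_j,\theta_{j+1})$-separated in $\cH$. Such a $j$ exists because a tail has fewer than $k^2$ pairs. The resulting blocks are \textit{tail blocks of level $j$}, and each vertex is in at most $d_j=d(k,\theta_j)$ of them. If $a$ is a tail block of exactly $m_a$ core edges of level $j$, we will add it to $S$ with probability
$$p_a:=\frac{m_a}{c_*D}+\frac{\eps}{d_j}.$$

A point of $P$ is covered by a line with probability $(1-\lambda)/c\le(1-2\beta)/c_*$. With \ref{S3}, this shows that the intended probabilities of all the objects containing any one vertex sum to at most $1/c_*+(k^2+1)\eps$. Therefore
\begin{equation}\label{eq:budget}
\text{the objects meeting a set of at most $t-1$ vertices have total probability at most }1-\gamma.
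\end{equation}

Process the levels in increasing order. Split the blocks of level $j$ into $kd_j$ matchings, and process these in turn. When $a$ is reached, \eqref{eq:budget} shows that it is disjoint from the current $S$ with some probability $f_a\ge p_a+\gamma$. Add $a$ if this happens and an independent coin of bias $p_a/f_a\in[\eps/d_j,1-\gamma]$ succeeds.

The tail blocks of a given edge of level $j$ are all added if three things happen: its tail is uncovered before level $j$, their coins succeed, and the coins of all other level-$j$ blocks meeting the tail fail. This has probability at least $\gamma^{kd_j+1}(\eps/d_j)^k$. Hence there is $K_j$, not depending on $\theta_{j+1}$, such that this probability is at least $2n/K_j$ and the selection up to level $j$ is $K_j$-local.

\smallskip\noindent\textit{Weighting core edges.}
For $e\in C_L$, let $B(e)$ consist of $L$ and the tail blocks of $e$. Call $e$ \textit{regular} if the indicator of $L$ shares no input with those of its tail blocks. All but $O(1)$ edges of $C_L$ are regular, since their tails are disjoint. A regular edge of level $j$ has $\pi_e:=\p[B(e)\subseteq S]\ge1/K_j$.

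For each $j$, apply Lemma~\ref{lem:crowd} to the regular edges of level $j$ with $\eta=\eps/K_j$. This is allowed because two tail blocks lie together in at most $\theta_{j+1}D$ of the sets $B(e)$, and a line and a tail block lie together in at most one. Put
$$w(e)=\frac1{(1+\beta)q\pi_e}$$
if $e$ is regular, $B(e)\subseteq S$, and no tail block of $e$ is crowded. Give all other core edges weight zero. The total weight at a tail block is at most $(c_*+\eps)D/q\le1$. The total weight at a pair of tail blocks is at most $\theta_{j+1}K_j\le\eps$.

Fix a line $L$. The sum of $\mathbf 1[B(e)\setminus\{L\}\subseteq S]/\pi_e$ over the regular $e\in C_L$ has bounded $O(1)$-local terms, and its mean is at least $(1-2\beta)cD/(1-\lambda)-O(1)$. By Lemma~\ref{lem:crowd}, whp the edges with a crowded tail block contribute at most $k^2\eps D$ to it. Since $\lambda\ge30\beta$, whp
\begin{equation}\label{eq:line}
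L\notin S\quad\text{or}\quad\sum_{e\in C_L}w(e)\ge1+\beta.
\end{equation}

\smallskip\noindent\textit{Sampling all colors.}
Sample independent enlarged pairs $(S_\alpha,w_\alpha)$ for $\alpha\in[q]$, running cyclically through the phases. Define $\Gamma_P$ as the set of $\alpha$ for which no line of $P$ was added to $S_\alpha$. Protect each color at each vertex independently with probability $\rho$. Declare $\alpha$ spare for $e$ if every vertex in the tail of $e$ has $\alpha$ protected, is uncovered by $S_\alpha$, and is not a point of any $P$ with $\alpha\in\Gamma_P$. By \eqref{eq:budget}, this has probability at least $(\gamma-t\lambda)\rho^t\ge\kappa$.

A vertex is in the tails of at most $n$ edges of any $C_P$. Hence each count in \ref{P1}, \ref{P2}, \ref{P4}, and \ref{P5} is a sum of $O(1)$-local indicators, and the required bound holds whp. In \ref{P5}, the failure probability for given $F$ and $T$ is $\exp(-\Omega(D^2))$, which allows a union bound over the at most $4^q$ choices for each $P$. Also, whp a given ordinary edge satisfies \eqref{eq:ordinary}, and a given core edge satisfies $\sum_\alpha w_\alpha(e)\le1$. By the Local Lemma, fix an outcome in which all these events hold, along with \eqref{eq:line} for every line and color.

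Let $A$ consist of the ordinary edges and the pairs $(P,\alpha)$ with $\alpha\notin\Gamma_P$. Let $B$ consist of the core edges and the pairs $(a,\alpha)$, where $a\in S_\alpha$ is not one of the added lines. Ordinary edges give auxiliary edges as in the proof of Theorem~\ref{thm:stab}. A core edge $e$ with $w_\alpha(e)>0$ gives the auxiliary edge
$$\{(P(e),\alpha),\,e\}\cup\{(a,\alpha):a\text{ is a tail block of }e\}$$
of weight $w_\alpha(e)$. Loads are at least $1+\min\{\beta,\delta/(2t)\}$ in $A$, at most $1$ in $B$, and at most $\eps$ on pairs. So Lemma~\ref{lem:match}(a) gives a matching covering $A$.

This matching defines a partial coloring, which is proper because each $S_\alpha$ is a matching. Every ordinary edge is colored, and the colors used on $C_P$ are exactly those outside $\Gamma_P$. Finally, \ref{P3} holds because every edge of color $\alpha$ is covered by $S_\alpha$.
\end{proof}

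\subsection{Proof of Theorem~\ref{thm:exact}}

The edges of $C_P$ pairwise intersect, so each color outside $\Gamma_P$ appears on exactly one of them. In particular, at most $|\Gamma_P|\le2\lambda q$ of them are uncolored. Call a color \textit{clean} at $P$ if it lies outside $\Gamma_P$ and no edge outside $C_P$ of that color meets $V(P)$. All but $2\lambda q+2n\beta D\le3\lambda q$ colors are clean at $P$. We first spread out the uncolored edges.

\begin{lemma}\label{lem:spread}
In Lemma~\ref{lem:partial}, we may also require that every vertex lies in $O_t(\sqrt\lambda D)$ uncolored edges.
\end{lemma}

\begin{proof}
Let $m=64t^2$. By a random partition and the Local Lemma, split the uncolored edges into $m$ groups of maximum degree at most $2D/m$. Let $\ell=\lfloor\lambda^{-1/2}\rfloor$. At each vertex, split the edges containing it into at most $D/\ell+1$ \textit{bundles} of size at most $\ell$. We treat the groups one at a time.

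For an edge $e\in C_P$ of the current group, an \textit{option} is a color $\alpha$ that is currently clean at $P$, appears at no vertex of the tail of $e$, and is protected at no vertex of $e$. The number of options is at least
$$q-3\lambda q-(t-1)D-2k\rho q\ge D/(2t).$$
To use an option, we uncolor the edge $f\in C_P$ of color $\alpha$ and give $\alpha$ to $e$.

Represent this option by an auxiliary edge consisting of $e\in A$, the pairs $(v,\alpha)$ for $v\in e$, and the bundles containing $f$. It has size at most $4t$. Distribute weight $1$ evenly over the options of $e$. A pair $(v,\alpha)$ then has load at most $4t/m$, and a bundle has load at most $\ell\cdot2\lambda q\cdot2t/D$. Both are at most $1/(16t)$. By Lemma~\ref{lem:match}(b), we can choose disjoint options for all edges of the group and use them simultaneously.

The coloring stays proper, and the sets $\Gamma_P$ do not change. No color is introduced at a vertex where it is protected, so \ref{P3} persists. Each group uncolors at most one edge of each bundle. At the end, each vertex therefore lies in at most $m(D/\ell+1)$ uncolored edges.
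\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:exact}]
Let $\varphi$ be the coloring from Lemma~\ref{lem:spread}. Call $\alpha\in\Gamma_P$ \textit{blocked} if every line of $P$ meets an edge of color $\alpha$. By Fact~\ref{fact:block}, a blocked color accounts for at least $t$ incidences between points of $P$ and edges outside $C_P$. There are at most $nD-t|C_P|$ such incidences, so at most $q-|C_P|$ colors are blocked.

The number of uncolored edges in $C_P$ is exactly $|\Gamma_P|-(q-|C_P|)$. We can therefore assign distinct unblocked colors $\alpha_e\in\Gamma_P$ to these edges $e$. For each of them, fix a line $L_e$ of $P$ that meets no edge of color $\alpha_e$.

An \textit{option} for $e$ is now a pair $(f,g)$ of distinct edges of $C_P$ with clean colors such that $g\in C_{L_e}$ and
$$\varphi(f)\text{ is spare for }e,\qquad\varphi(g)\text{ is spare for }f,\qquad\alpha_e\text{ is spare for }g.$$
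To use it, we give $e,f,g$ the colors $\varphi(f),\varphi(g),\alpha_e$, respectively. All but $3\lambda q$ edges of $C_P$ have clean colors. So by \ref{P4}, there are at least $\kappa D/(8t)$ choices of $f$ satisfying the first condition, and at least as many choices of $g$ satisfying the third. By \ref{P5}, $e$ has $\Omega_t(D^2)$ options.

Represent an option by an auxiliary edge consisting of $e\in A$, the edges $f$ and $g$, and the pairs
$$(v,\varphi(f))\text{ for }v\in e,\qquad(v,\varphi(g))\text{ for }v\in f,\qquad(v,\alpha_e)\text{ for $v$ in the tail of }g.$$
Distribute weight $1$ evenly over the options of $e$, so that each has weight $O_t(D^{-2})$. A colored edge lies in at most $2\lambda q\cdot2q$ options. A pair $(v,\alpha)$ can occur in three ways.
\begin{itemize}
\item In the first, there are $O_t(\sqrt\lambda D)$ choices of $e$. Then $f$ is determined, and there are at most $q$ choices of $g$.
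\item In the second, there are at most $D$ choices of $f$. Then $g$ is determined, and there are at most $2\lambda q$ choices of $e$.
\item In the third, there are at most $2\lambda D$ choices of $g$, by \ref{P2}. Then $e$ is determined, and there are at most $q$ choices of $f$.
\end{itemize}
Thus all loads in $B$ are $O_t(\sqrt\lambda)$, and the rank is at most $3k+3$. Since $\beta$ is small, Lemma~\ref{lem:match}(b) gives disjoint options for all uncolored edges. Use them simultaneously.

It remains to check that the resulting coloring is proper. Suppose that an edge of $C_P$ receives a new color $\alpha$. Its tail meets no old edge of color $\alpha$, by \ref{P3}. If $\alpha$ is clean, the only old edge of color $\alpha$ meeting its line is recolored by the same option. If $\alpha=\alpha_e$, its line is $L_e$, which meets no such edge.

Two recolored edges with the same new color come from different options. By disjointness, they could meet only at a point of some $L_e$, with color $\alpha_e$. But only one edge of $C_{P(e)}$ receives $\alpha_e$, and by \ref{P3} no edge whose tail meets $P(e)$ receives it. Hence $\chi'(\cH)\le q$.
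\end{proof}

\subsection{Proof of Corollary~\ref{cor:class}}

If $k<2t$, apply Theorem~\ref{thm:exact}. If no plane exists, apply Theorem~\ref{thm:stab}.

Otherwise, let $2t\mid D$, so that $q=cD$ is even and $\chi'(K_{q+1})=q+1$. Take disjoint planes $P_u$ for $u\in V(K_{q+1})$. Assign to each edge at $u$ a line of $P_u$, using each line $D/t$ times. Replace each edge by the union of its two lines and $k-2t$ new vertices. The resulting hypergraph is $k$-uniform and $t$-simple, has maximum degree $D$, and has the same line graph as $K_{q+1}$. Its chromatic index is therefore $cD+1$. \qed

\section{A rounding procedure and the proof of Theorem~\ref{thm:sample}}\label{sec:sample}

\subsection{Rounding a fractional matching}

A \textit{fractional matching} is a nonnegative edge weighting in which every vertex has load at most $1$. Given $\beta$ and an edge weighting, call a plane \textit{heavy} if all its lines are edges of weight at least $(1-\beta)/t$.

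\begin{lemma}\label{lem:round}
For $t\ge2$ and sufficiently small $\beta>0$ there is $b\in[c_*,c)$ such that for all $d,N\in\mathbb N$ and $\eps>0$ there is $K$ with the following property. Let $\cB$ be a hypergraph without repeated edges, of rank at most $t$ and maximum degree at most $d$. Let $x$ be a fractional matching of $\cB$ with no heavy plane. Then there are $K$-local random matchings $M_1,\dots,M_N$ such that for each edge $e$,
$$\p[e\in M_s]\le x_e/b\ \text{ for all }s,\qquad\p[e\in M_s]\ge x_e/b-\eps\ \text{ for all but at most one }s.$$
\end{lemma}

The use of linear independence to find vertices of small degree goes back to F\"uredi \cite{Fu}. The peeling inequality below is that of Chan and Lau \cite{CL}, and peeling in rounds is also used in \cite{QLS}. To get close to linear independence we use a local version of the random walks of discrepancy theory, such as the one in \cite{LM}.

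\begin{proof}
Let $b=c-\delta$, with $\delta$ small in terms of $t$ and $\beta$. Then choose $\eta$ small and integers $\tau,m,T$ large, each in terms of everything before it. We identify $\cB$ with its edge set. Distances and closed neighborhoods $N[\cdot]$ refer to its line graph, so $|N[e]|\le td$.

\smallskip\noindent\textit{Step 1: a random walk.}
Start at $y^0=(1-\eta)x$. An edge $e$ is \textit{active} at time $i$ if $y^i_e>\eta$ and $e$ meets no plane that is heavy for $y^i$. Let $A$ be the vertex--edge incidence matrix, let $J_i$ be the coordinate projection onto the active edges, and let $A_i=AJ_i$. For $0\le i<T$, put
$$Q_i=J_i\Big(I-\frac{A_i^{\mathsf T}A_i}{td}\Big)^m,\qquad y^{i+1}=y^i+\sqrt{\tau/T}\,Q_ig^i,$$
where $g^i$ is a fresh vector of independent uniform signs. Let $y=y^T$, so that $\E y=y^0$.

Since $\|A_i\|^2\le td$, the matrix $Q_i$ is a symmetric contraction. Its entries vanish between edges at distance more than $m$. So for large $T$, each step changes each coordinate by at most $\eta$, and hence $y\ge0$. Inactive edges keep their weights, so heavy planes stay heavy and inactive edges stay inactive. Also,
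$$\|AQ_i\|^2\le\max_{0\le z\le td}z\Big(1-\frac z{td}\Big)^{2m}\le\frac{td}m.$$
Thus the final load of a vertex has mean at most $1-\eta$ and variance at most $\tau td/m$. Call a vertex \textit{overloaded} if this load exceeds $1$. For large $m$, each vertex is overloaded with probability at most $\eta/(t^2d)$, and $\E[y_e^2]\le2$ for every $e$.

For $X\subseteq\cB$, let $X^0$ consist of the edges of $X$ that are active at time $T$ and contain no overloaded vertex. Let $Z(X)$ be the space of vectors in $\ker A$ supported on $X^0$. Every $Q_i$ fixes $Z(X)$ pointwise, so $\sum_{e\in X}(Q_i^2)_{ee}\ge\dim Z(X)$. On the other hand, $(\tau/T)\sum_i\E(Q_i^2)_{ee}=\Var y_e\le2$. For every fixed $X$ we obtain
\begin{equation}\label{eq:null}
\E\dim Z(X)\le2|X|/\tau.
\end{equation}

\smallskip\noindent\textit{Step 2: peeling.}
Define $X^{i+1}=\{e\in X^i:y(N[e]\cap X^i)>b\}$. Let $\Bad(X)$ be the set of $e\in X^\tau$ that contain a vertex of degree more than $t$ in $X^\tau$, or satisfy $|y_e-1/t|>t\delta$. The set $\Bad(X)$ is increasing in $X$. We claim that
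\begin{equation}\label{eq:bad}
\E|\Bad(X)|\le3t^2d|X|/\tau.
\end{equation}

Choose $i<\tau$ with $|X^i\setminus X^{i+1}|\le|X|/\tau$, and let $W$ be the set of vertices covered by $X^i\setminus X^{i+1}$. Suppose that $v\notin W$ has degree between $1$ and $t$ in $X^i$. Let $z$ be its load in $X^i$, and let $e$ be an edge of $X^i$ at $v$ of largest weight. Then
$$b<y(N[e]\cap X^i)\le z+(t-1)(1-y_e),$$
so $z-(t-1)y_e>1/t-\delta$. It follows that $v$ has degree exactly $t$ and all its edges have weight more than $1/t-\delta$. As $z\le1$, these weights are within $t\delta$ of $1/t$.

Thus every edge of $\Bad(X)$ meets $W\cup W'$, where $W'$ is the set of vertices of degree more than $t$ in $X^i$. Moreover,
$$|W'|-t|W|\le\sum_{v\in V(X^i)}(\deg_{X^i}(v)-t)\le t\big(|X^i|-|V(X^i)|\big)\le t\dim Z(X),$$
where $V(X^i)$ is the set of vertices covered by $X^i$. Since $|W|\le t|X|/\tau$, the claim follows from \eqref{eq:null}.

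\smallskip\noindent\textit{Step 3: from averages to individual edges.}
Let $\phi(X)=\{e:\p[e\in\Bad(X)]>\eta\}$ and $\vartheta=1/(2td)$. The map $\phi$ is deterministic and increasing. By \eqref{eq:bad}, $|\phi(X)|\le\vartheta^N|X|/2$ for large $\tau$.

Start with $X_0=\cB$ and $X_i=\emptyset$ for all other integers $i$. Repeatedly replace $X_i$ by $N[X_{i+1}]\cup\phi(X_{i-N})$, simultaneously for all $i\ge1$. The sets only grow, and the bounds $|X_i|\le\vartheta^i|\cB|$ are preserved, so the process stabilizes. Let $h(e)$ be the largest $i$ with $e\in X_i$ at that point. The values of $h$ on intersecting edges differ by at most one.

For $s\in[N]$, let $U_s=\{e:h(e)\not\equiv s\pmod N\}$. Each edge lies in all but one of these sets. A component $Y$ of $U_s$ lies in $X_i\setminus X_{i+N}$ for some $i\ge0$, so it misses $\phi(X_i)$. Since $\Bad(U_s)\cap Y=\Bad(Y)\subseteq\Bad(X_i)$, we get
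\begin{equation}\label{eq:each}
\p[e\in\Bad(U_s)]\le\eta\quad\text{for every }e\in U_s.
\end{equation}

\smallskip\noindent\textit{Step 4: selecting the matching.}
Fix $s$, write $U=U_s$, and condition on the walk. Let $\cP$ be the set of heavy planes with no overloaded point. Since $(t+1)(1-\beta)/t>1$, two of them have the same lines through any common point. Hence distinct planes of $\cP$ are disjoint. A \textit{side edge} is an edge with no overloaded vertex that meets a plane of $\cP$ and is not one of its lines.

We build $M_s$ in four stages, using fresh randomness. Every edge $e$ considered in them will be selected with conditional probability exactly $y_e/b$. An edge is \textit{free} if it meets no edge selected so far.

(a) \textit{The edges of $C:=U^\tau\setminus\Bad(U)$.} Degrees in $C$ are at most $t$, so $|N[e]\cap C|\le n$ for $e\in C$. If $n$ edges of $C$ were pairwise intersecting, equality in this count would force them to form a plane. That plane would be heavy, which is impossible because its lines are active.

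Give the edges of $C$ independent uniform labels. Call $e$ a \textit{winner} if it has the least label in $N[e]\cap C$. Select each winner $e$ with probability $|N[e]\cap C|/n$, so that every edge of $C$ is selected with probability $1/n$.

Each $e\in C$ is now free with probability at least $1/(2n^4)$. This is clear if $|N[e]\cap C|<n$. Otherwise $N[e]\cap C$ contains two disjoint edges, and both are selected with probability at least $n^{-2}\binom{2n}2^{-1}$. The number of selected edges in $N[e]$ has mean $1$, so it is zero with at least this probability.

Draw new labels and add all free winners. Each $e\in C$ is now selected with probability at least $1/n+1/(2n^5)$. For small $\delta$, this exceeds $(1/t+t\delta)/b\ge y_e/b$. Discard selected edges independently to bring the probability down to $y_e/b$.

(b) \textit{The edges of $U^0\setminus U^\tau$.} For $i=\tau-1,\dots,0$, process $U^i\setminus U^{i+1}$ one class at a time, using a fixed partition of $\cB$ into $td$ matchings. When $e$ is reached, it is free with probability at least
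$$1-\big(y(N[e]\cap U^i)-y_e\big)/b\ge y_e/b.$$
Add $e$ if it is free and an independent coin of the appropriate bias succeeds.

(c) \textit{The side edges.} Process these in the same way. At a point of $P\in\cP$, the edges other than lines of $P$ have total weight at most $\beta$. So a side edge $e$ is free with probability at least
$$1-(t-1+\beta-y_e)/b\ge\big(y_e+1/(2t)\big)/b,$$
and its coin has bias at most $2ty_e$.

(d) \textit{The lines of each $P\in\cP$.} Among the edges considered so far, only side edges meet $P$, and they have total weight at most $n\beta$. So all lines of $P$ are free with probability at least $1-n\beta$. By Fact~\ref{fact:block}, a single side edge cannot meet every line. As the coins are independent, some line is free with probability at least $1-(2tn\beta)^2$.

The plane $P$ was not heavy at time $0$, and its weights stopped changing when it became heavy. Hence some line $L$ has $y_L\le(1-\beta)/t+\eta$. Every other line contains $t-1$ of the $(t-1)^2$ points outside $L$. Therefore
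$$y(P)\le t-1+y_L\le b-\beta/(2t).$$
For small $\beta$, this gives $y(P)/b\le1-(2tn\beta)^2$. It also gives $y(\mathcal L)/b\le1-1/(2t^2)\le1-n\beta$ for every proper subset $\mathcal L$ of the lines. Thus every set $\mathcal L$ of lines satisfies
$$y(\mathcal L)/b\le\p[\text{some line of $\mathcal L$ is free}].$$
By the weighted form of Hall's theorem, there is a random rule that looks at the set of free lines, picks at most one of them, and picks each line $L$ with overall probability $y_L/b$. Apply it to every $P\in\cP$.

\smallskip
We now remove the conditioning. Clearly $\p[e\in M_s]\le\E y_e/b\le x_e/b$. An edge $e\in U_s$ is left out of all four stages only if $y_e\le\eta$, or $e\in\Bad(U_s)$, or some edge of $N[e]$ has an overloaded vertex. By \eqref{eq:each} and Step 1, the last two events have total probability at most $2\eta$. The Cauchy--Schwarz inequality gives
$$b\,\p[e\in M_s]\ge(1-\eta)x_e-\eta-2\sqrt\eta\ge x_e-\eps.$$

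Finally, the construction has a bounded number of rounds, and each round looks a bounded distance. By induction on the rounds, each conditional probability used in Step 4 depends only on the values of $y$ within bounded distance. The set $U_s$ is deterministic. Grouping the random choices into one input per edge, we see that $M_s$ is $K$-local for some $K$ independent of $\cB$ and $x$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:sample}}

We may assume that $\beta$ is small. Take $b$ from Lemma~\ref{lem:round} and let $\delta=(c-b)/2$. We may also assume that $\eps$ is small in terms of $t$ and $\delta$. Let $N=\lceil k^2/\eps\rceil$, and choose $1=\theta_1>\dots>\theta_{N+1}>\xi>0$, each sufficiently small in terms of the earlier constants. There will be one phase for each $(i,s)\in[N]^2$.

Fix $i$, and let $\cB$ be the set of blocks of the $(\theta_i,\theta_{i+1})$-separated edges. It has maximum degree at most $d=d(k,\theta_i)$. Write $B(e)$ for the set of blocks of a separated edge $e$, and let $x_aD$ be the number of separated edges with $a\in B(e)$. Then $\sum_{a\ni v}x_a\le\deg(v)/D$, there is no heavy plane, and $x_a\le\xi$ whenever $|a|>t$.

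Put $\rho=\eps/(kd)$. Apply Lemma~\ref{lem:round}, with error $\rho$, to the blocks of size at most $t$, obtaining $M_1,\dots,M_N$. In phase $(i,s)$, mark each block of $\cB$ independently with probability $\rho$. Let $S$ consist of the marked blocks that meet no other marked block, together with the blocks of $M_s$ that meet no marked block. This is a matching, and \ref{S3} holds since $b\ge c_*$. We also have
$$\pi_e:=\p[B(e)\subseteq S]\ge(1-\eps)\rho^k,\qquad\p[a\in S]\ge(1-\eps)\big(\p[a\in M_s]+\rho\big).$$
So there is $K_i$, not depending on $\theta_{i+1}$, such that $S$ is $K_i$-local and $\pi_e\ge1/K_i$.

As $\xi\le\rho$, each block $a$ satisfies $\p[a\in S]\ge(1-\eps)x_a/b$ for all but at most one $s$. Call an edge \textit{eligible} if it is separated and all its blocks satisfy this inequality. An edge fails to be separated for at most $\binom k2$ values of $i$, so it is eligible in at least $(1-2\eps)N^2$ phases.

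Apply Lemma~\ref{lem:crowd} to the eligible edges with $\eta=\eps/(kK_i)$, and let $\Lambda=b/(1-\eps)+\eps$. Set $w(e)=1/(\Lambda D\pi_e)$ if $e$ is eligible, $B(e)\subseteq S$, and no block of $e$ is crowded. Set $w(e)=0$ otherwise.

Property \ref{S1} is immediate. The weight at a member of $S$ is at most $1$ by the definition of crowded. The weight at two members is at most $\theta_{i+1}K_i\le\eps$, so \ref{S2} holds. An eligible edge has $\E[w(e)]\ge(1-\eps)/(\Lambda D)$, which gives \ref{S4} for small $\eps$. Each weight reads $O(D)$ inputs and each input is read by $O(D^2)$ weights, so $w$ is $D^3$-local. Taking $K$ larger than $N^2$ and all the $K_i$ and $d(k,\theta_i)$ completes the proof. \qed

\section{A counterexample to Kahn's conjecture}\label{sec:counter}

We construct a hypergraph in which every large matching is close to one of a prescribed family. Coloring it then becomes a set cover problem with a large integrality gap. The ingredients come from hardness of approximation: the biased long code of Dinur and Safra \cite{DS}, the zig-zag product \cite{RVW}, and the cycle gadget for three-dimensional matching \cite{GJ}.

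\subsection{Nearly intersecting families}

Let $r$ be a large integer, let $p=1/r$, and let $\Omega$ be a nonempty finite set. Form random disjoint sets $A,B\subseteq\Omega$ by independently placing each element in $A$, in $B$, or in neither, with probabilities $p$, $p$, and $1-2p$. The next lemma is in the spirit of Dinur and Friedgut \cite{DF}. Its proof uses a fourth-moment argument as in \cite{KLLM}.

\begin{lemma}\label{lem:star}
If $f:2^\Omega\to[0,1]$ and $\E[f(A)f(B)]\le p^5$, then $\E[f(A)\mathbf 1[\omega\notin A]]\le p^{3/2}$ for some $\omega\in\Omega$.
\end{lemma}

\begin{proof}
Use the orthonormal basis $\psi_S(A)=\prod_{\omega\in S}(\mathbf 1[\omega\in A]-p)/\sqrt{p(1-p)}$. With $\varrho=p/(1-p)$, all functions $g,h$ satisfy
\begin{equation}\label{eq:fourier}
\E[g(A)h(B)]=\sum_S(-\varrho)^{|S|}\hat g(S)\hat h(S).
\end{equation}

We claim that if $0\le g\le f$ and $\mu:=\E g\ge p^{3/2}$, then $\E[g\mid\omega\in A]\ge p^{3/4}/4$ for some $\omega$. Let $\ell=\sum_\omega\hat g(\{\omega\})\psi_{\{\omega\}}$ and $W=\E\ell^2$. By \eqref{eq:fourier}, $p^5\ge\mu^2-\varrho W-\varrho^3\mu$. Hence $W\ge\mu^2/(2p)$, and in particular $W^2\ge6\mu^3$.

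The terms of $\ell$ are independent, have mean zero, and are bounded in absolute value by $z:=\max_\omega|\E[g\mid\omega\in A]-\mu|$. So H\"older's inequality gives
$$W^4=(\E[g\ell])^4\le\mu^3\,\E\ell^4\le\mu^3(3W^2+z^2W).$$
Thus $z^2\ge W^3/(2\mu^3)\ge\mu^3/(16p^3)$, which implies $z\ge p^{3/4}/4$ and $z>\mu$. As $g\ge0$, a deviation larger than $\mu$ must be upward. This proves the claim.

Suppose the lemma fails. Apply the claim to $f$ to obtain $\omega$, and then to $f(A)\mathbf 1[\omega\notin A]$ to obtain $\omega'\ne\omega$. Condition on the event that $\omega\in A$ and $\omega'\in B$, which has probability $p^2$. Then $f(A)$ and $f(B)$ become functions of the other coordinates, with means $\mu_1,\mu_2\ge p^{3/4}/4-p\ge p^{3/4}/5$. By \eqref{eq:fourier}, their product has mean at least $\mu_1\mu_2-\varrho\sqrt{\mu_1\mu_2}\ge p^{3/2}/50$. So $\E[f(A)f(B)]\ge p^{7/2}/50>p^5$, a contradiction.
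\end{proof}

\subsection{A covering problem}

Given graphs $F$ and $G$ on the same vertex set, call a matching of $G$ \textit{admissible} if the vertices it covers are independent in $F$.

\begin{lemma}\label{lem:cover}
For all large $r$ and all $m\ge2$, there are graphs $F,G$ on a set $U$, with $\Delta(F)\le r^{O(1)}$ uniformly in $m$, such that:
\begin{enumerate}[label=\textup{(\alph*)}]
\item $E(G)$ has a fractional cover by admissible matchings of total weight $2rm$;
\item any family of at most $\frac1{10}rm\log r$ admissible matchings misses at least $m|U|/r$ edges of $G$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\Omega$ be the disjoint union of sets $\Omega_1,\dots,\Omega_m$ of size $r^3$. Let $V$ be the set of pairs $v=(z,z')$ of vectors in $\mathbb Z_r^\Omega$ that differ in every coordinate. The \textit{label} of $v$ is $A(v)=\{\omega:z_\omega=0\}$. Put $\iota(z,z')=(z',z)$. For uniform $v$, the pair $(A(v),A(\iota v))$ is distributed as $(A,B)$.

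On each class of vertices with a common label, place a regular multigraph of degree $r^{O(1)}$, loops allowed, whose nontrivial normalized eigenvalues have absolute value at most $p^5/2$. To obtain these, take constant-degree expanders, which exist on every number of vertices (see \cite{Di}), add loops, and pass to a power of exponent $O(\log r)$. Let $T$ be the resulting averaging operator on functions on $V$.

Join $u$ and $v$ in a graph $F_0$ if the $(u,v)$ entry of $T\iota T$ is positive. Then $F_0$ has maximum degree $r^{O(1)}$, and adjacent vertices have disjoint labels. Loops can occur only at vertices with empty label, and we delete them.

Let $I$ be an independent set of $F_0$ with no empty label, and let $f(A)$ be its density in the class with label $A$. Under the uniform measure, $T\mathbf 1_I$ is within $p^5/2$ of $v\mapsto f(A(v))$ in $L^2$. Also $\langle T\mathbf 1_I,\iota T\mathbf 1_I\rangle=0$. Hence $\E[f(A)f(B)]\le p^5$, and Lemma~\ref{lem:star} gives $\omega$ with
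\begin{equation}\label{eq:decode}
|\{v\in I:\omega\notin A(v)\}|\le p^{3/2}|V|.
\end{equation}

Let $U=V\times\{1,2\}$, and join two vertices in $F$ if their first coordinates are adjacent in $F_0$. For $j\in[m]$, let $\sigma_j$ be the permutation of $V$ that adds $1$ to all coordinates of $z$ and $z'$ outside $\Omega_j$. Then
\begin{equation}\label{eq:labels}
A(v)\cap A(\sigma_jv)=A(v)\cap\Omega_j.
\end{equation}
Whenever this set has size at least $r^2/2$, let $G$ have an edge $e(v,j)$ joining $(v,1)$ to $(\sigma_jv,2)$. By Chebyshev's inequality, this omits at most a $4/r^2$ fraction of the pairs $(v,j)$.

For $\omega\in\Omega_j$, the edges $e(v,j)$ with $\omega\in A(v)$ form a matching. It is admissible, because all the labels involved contain $\omega$. Giving weight $2/r^2$ to each of these $r^3m$ matchings proves (a).

For (b), take $q\le\frac1{10}rm\log r$ admissible matchings. For each, apply \eqref{eq:decode} to the projection of its vertex set to $V$. Let $R$ be the set of elements $\omega$ so obtained. By \eqref{eq:labels}, each matching contains at most $2p^{3/2}|V|$ edges $e(v,j)$ with $A(v)\cap\Omega_j\cap R=\emptyset$. By convexity, the fraction of all pairs $(v,j)$ with this property is
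$$\frac1m\sum_j(1-p)^{|R\cap\Omega_j|}\ge(1-p)^{q/m}\ge r^{-1/5}.$$
So the number of missed edges is at least $\big(r^{-1/5}-4r^{-2}-\tfrac15r^{-1/2}\log r\big)m|V|\ge m|U|/r$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:counter}}

Adding vertices of degree one to edges changes neither $\chi'$ nor $\chi'_f$, so it suffices to control the rank. We give one construction with ratio $\Omega(\log k)$ for large $k$, and one of rank $3$ with ratio bounded away from $1$. Together they prove the theorem. Take $F,G,U$ from Lemma~\ref{lem:cover}.

\smallskip\noindent\textit{Large rank.}
Define $\cH$ on $U\cup E(F)$. For each $uv\in E(G)$, it has an edge consisting of $u$, $v$, and all edges of $F$ incident with $u$ or $v$. Each single edge of $G$ is admissible by (a), so the matchings of $\cH$ correspond exactly to the admissible matchings of $G$. Thus
$$\chi'_f(\cH)\le2rm,\qquad\chi'(\cH)>\tfrac1{10}rm\log r.$$
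The rank is $r^{O(1)}$, so for large $k$ we may take $r=k^{\Omega(1)}$. Since $\chi'\le k\Delta\le k\chi'_f$, we have $\chi'_f(\cH)\to\infty$ as $m\to\infty$.

\smallskip\noindent\textit{Rank three.}
Fix a large $r$ with $\log r\ge40$. Let $\ell\ge2$ be an integer upper bound on $\Delta(F)$ that does not depend on $m$, and put $D=2rm$. For each $u\in U$, take a cycle on $2\ell$ new vertices, and call its edges alternately \textit{on} and \textit{off}. Add the vertex $u$ to one of its off edges. For each $uv\in E(F)$, add a common new vertex to one on edge of $u$ and one on edge of $v$, enlarging each on edge at most once.

Let $a_u$ be the total weight of the matchings in (a) that cover $u$. Let $\cH$ consist of $\lfloor a_u\rfloor$ copies of each on edge of $u$ and $\lfloor D-a_u\rfloor$ copies of each off edge of $u$, for all $u$, together with the edges of $G$. Its rank is at most $3$, and every cycle vertex has degree at least $D-1$.

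An admissible matching extends by the on edges of the vertices it covers and the off edges of all other vertices. Hence $D-1\le\chi'_f(\cH)\le D$.

Let $\eps=1/(8\ell r^2)$, and suppose that $\cH$ has a proper coloring with at most $(1+\eps)D$ colors. Call a color \textit{defective} at $u$ if it misses some vertex of the cycle of $u$. At most $2\ell(\eps D+1)$ colors are defective at $u$. Suppose that an edge of $G$ at $u$ has a color that is not defective at $u$. That color induces a perfect matching of the cycle and avoids the off edge containing $u$, so it uses every on edge of $u$. This cannot happen for one color at both ends of an edge of $F$.

Now delete each edge of $G$ whose color is defective at one of its ends. What remains is covered by at most $2D\le\frac1{10}rm\log r$ admissible matchings. The number of deleted edges is at most
$$2\ell(\eps D+1)|U|=\Big(\frac m{2r}+2\ell\Big)|U|,$$
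which contradicts (b) for large $m$. Therefore $\chi'(\cH)>(1+\eps)\chi'_f(\cH)$. \qed

\end{document}
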